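\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{dsfont}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Coloc}{\operatorname{Coloc}}
\newcommand{\cosupp}{\operatorname{cosupp}}
\newcommand{\fHom}{\operatorname{\mathcal{H}\!\!\;\mathit{om}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\StMod}{\operatorname{\mathsf{StMod}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\col}{\colon}
\newcommand{\lto}{\longrightarrow}
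\newcommand{\xra}{\xrightarrow}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfG}{\mathsf G}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sfT}{\mathsf T}
\newcommand{\Tc}{\mathsf T^{\mathsf c}}
\newcommand{\Afp}{\mathsf A^{\mathrm{fp}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gam}{\varGamma}
\newcommand{\lam}{\varLambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathds 1}

\title{Stratification implies costratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every stratified tensor triangulated category is shown to be
costratified. This answers a question of Benson, Iyengar, and Krause.
The proof needs neither a model nor a large cardinal axiom, and it
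applies also to stratification by the Balmer spectrum and by the
homological spectrum. One step is to show that a colocalizing
subcategory cogenerated by pure-injective objects equals its double
orthogonal. When the ideal of phantom maps is nilpotent, as it is for
spectra, the resulting correspondence between localizing and
colocalizing subcategories is extended to all radical localizing
ideals, with no stratification hypothesis.
\end{abstract}

\keywords{colocalizing subcategory, costratification, homological
residue field, phantom map, pure-injective object, stratification}

\subjclass[2020]{18G80 (primary); 18E45, 20J06, 55P60}

\maketitle \setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

Let $\sfT$ be a compactly generated tensor triangulated category whose
unit is compact and whose compact objects are dualizable. Given a
canonical action of a graded-commutative noetherian ring $R$ on $\sfT$,
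Benson, Iyengar, and Krause \cite{BIK} attach to each homogeneous prime
$\fp$ a localizing subcategory $\gam_\fp\sfT$ and a colocalizing
subcategory $\lam^\fp\sfT$. The category $\sfT$ is \emph{stratified} by
$R$ if each $\gam_\fp\sfT$ is zero or minimal among tensor ideal
localizing subcategories. It is \emph{costratified} by $R$ if each
$\lam^\fp\sfT$ is zero or minimal among Hom closed colocalizing
subcategories. They prove that costratification implies stratification,
and leave the converse open \cite[Theorem~9.7, Remark~9.8]{BIK}. Our
main result settles it.

\begin{theorem}
\label{ith:main}
If $\sfT$ is stratified by $R$, then it is costratified by $R$. The
same implication holds for stratification by the Balmer spectrum, and
for stratification by the homological spectrum.
\end{theorem}

The last two notions, from \cite{BHS} and \cite{BHSZ}, involve no ring
action; they are recalled in Section~\ref{se:costratification}. A
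colocalizing subcategory is \emph{Hom closed} if along with an object
$Y$ it contains all function objects $\fHom(X,Y)$. We call a tensor
ideal localizing subcategory a \emph{localizing ideal}.

\begin{corollary}
\label{ico:bijection}
If $\sfT$ is stratified in one of these three senses, then
$\sfS\mapsto\sfS^\perp$ and $\sfC\mapsto{}^\perp\sfC$ are mutually
inverse bijections
\[
\left\{\begin{gathered}\text{localizing}\\ \text{ideals of $\sfT$}
\end{gathered}\right\}
\longleftrightarrow
\left\{\begin{gathered}\text{Hom closed colocalizing}\\
\text{subcategories of $\sfT$}\end{gathered}\right\}.
\]
\end{corollary}

For the stable module category of a finite group this is the main
result of \cite{BIK}, which thus becomes a consequence of the
stratification theorem in \cite{BIK11}. Costratification has so far
been established one family of categories at a time. This was done for
commutative noetherian rings by Neeman \cite{Ne11}, for finite group
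schemes over a field in \cite{BIKP} and over a noetherian base in
\cite{BBIKP}, and for noetherian schemes in \cite{BCHS,Ve}. The closest
work is that of Barthel, Castellana, Heard, and Sanders \cite{BCHS}.
They use descent to verify that all stratified categories known to them
are costratified, and record the general implication as open. They also
explain its relation to set theory. By a theorem of Casacuberta,
Guti\'errez, and Rosick\'y \cite{CGR}, every colocalizing subcategory is
reflective if $\sfT$ has a combinatorial model and Vop\v{e}nka's
principle holds, and the implication then follows. We make neither
assumption.

Theorem~\ref{ith:main} rests on two results, in which stratification
plays no role. The first, proved in Section~\ref{se:null}, needs no
tensor product.

\begin{theorem}
\label{ith:pure}
For any class $\sfP$ of pure-injective objects in a compactly generated
triangulated category, one has $\Coloc(\sfP)=({}^\perp\sfP)^\perp$.
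\end{theorem}

The second result provides pure-injective objects in a colocalizing
subcategory about which little else is known. Balmer, Krause, and
Stevenson \cite{BKS} associate a pure-injective object $E$ with each
homological residue field of $\sfT$. We prove in
Theorem~\ref{th:residue} that, for \emph{any} object $Y$ with
$\fHom(E,Y)\ne0$, the biduality morphism
\[
E\lto\fHom(\fHom(E,Y),Y)
\]
is a split monomorphism. The two results are combined in
Theorem~\ref{th:classification}, which classifies the Hom closed
colocalizing subcategories whenever $\sfT$ is generated by minimal
localizing ideals that contain non-zero weak rings. All three cases of
Theorem~\ref{ith:main} are of this kind.

The bijection in Corollary~\ref{ico:bijection} makes no mention of
support, and one may ask how far it extends. A localizing ideal $\sfS$
is \emph{radical} if $X\otimes X\in\sfS$ implies $X\in\sfS$. In a
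stratified category each localizing ideal is radical. The following
result is proved in Section~\ref{se:radical}.

\begin{theorem}
\label{ith:radical}
Suppose that the ideal of phantom morphisms in $\sfT$ is nilpotent.
Then the radical localizing ideals form a set, each of them is the
kernel of a localization functor, and $\sfS\mapsto\sfS^\perp$ and
$\sfC\mapsto{}^\perp\sfC$ are mutually inverse bijections
\[
\left\{\begin{gathered}\text{radical localizing}\\
\text{ideals of $\sfT$}\end{gathered}\right\}
\longleftrightarrow
\left\{\begin{gathered}\text{Hom closed colocalizing subcategories}\\
\text{$\sfC$ of $\sfT$ such that ${}^\perp\sfC$ is radical}
\end{gathered}\right\}.
\]
\end{theorem}

The hypothesis holds when a skeleton of the compact objects has fewer
than $\aleph_\omega$ morphisms. Thus the theorem applies to spectra,
and to the derived category of any countable commutative ring. We do not
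know whether it remains true without the hypothesis on phantoms, or for
ideals that are not radical. Nor do we settle the analogue of
Theorem~\ref{ith:main} for categories without a tensor product, in the
sense of \cite[Remark~5.7]{BIK}.

\section{Purity}
\label{se:purity}

This section fixes notation and records the facts about purity that are
used later. Here and in Section~\ref{se:null}, $\sfT$ is any compactly
generated triangulated category with set-indexed coproducts, and $\Tc$
is a skeleton of its compact objects.

Subcategories are full and closed under isomorphisms. A triangulated
subcategory is \emph{localizing} if it is closed under coproducts, and
\emph{colocalizing} if it is closed under products. In either case it is
closed under direct summands. For a class $\sfP$ of objects,
$\Loc(\sfP)$ and $\Coloc(\sfP)$ are the smallest such subcategories
containing $\sfP$. We write ${}^\perp\sfP$ and $\sfP^\perp$ for the left
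and right orthogonals with respect to the graded groups $\Hom_\sfT^*$.
Note that ${}^\perp\sfP={}^\perp\Coloc(\sfP)$.

\subsection*{Pure-injective objects}
Let $\sfA$ be the Grothendieck category of additive contravariant
functors from $\Tc$ to abelian groups. The functor
\[
H\col\sfT\lto\sfA,\qquad HX=\Hom_\sfT(-,X)|_{\Tc},
\]
is homological, preserves coproducts, and reflects isomorphisms. A
morphism $\phi$ is \emph{phantom} if $H\phi=0$, and a \emph{pure
monomorphism} if $H\phi$ is a monomorphism. In an exact triangle
$X\to Y\to Z\to$, the first morphism is phantom precisely when the
second is a pure monomorphism.

An object $Q$ is \emph{pure-injective} if each phantom morphism ending
in $Q$ is zero. Morphisms to $Q$ then extend along pure monomorphisms;
in particular, pure monomorphisms starting in $Q$ split. We use two
results of Krause \cite[\S1]{Kr00}. Each object admits a pure
monomorphism to a pure-injective object. If $Q$ is pure-injective, then
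$HQ$ is injective in $\sfA$ and $H$ induces bijections
\begin{equation}
\label{eq:pinj}
\Hom_\sfT(X,Q)\xra{\sim}\Hom_\sfA(HX,HQ)\quad\text{for all }X\in\sfT.
\end{equation}

\subsection*{Homotopy colimits}
A sequence $X_0\xra{\alpha_0}X_1\xra{\alpha_1}\cdots$ has a homotopy
colimit $X_\infty$, defined by an exact triangle
\[
\coprod_nX_n\xra{\ 1-\alpha\ }\coprod_nX_n\lto X_\infty\lto.
\]
One has $HX_\infty\cong\varinjlim HX_n$, and each compatible family of
morphisms $X_n\to Z$ is induced by some morphism $X_\infty\to Z$.

\begin{lemma}
\label{le:hocolim}
If $\Hom_\sfT^*(\alpha_n,Y)=0$ for all $n$, then
$\Hom_\sfT^*(X_\infty,Y)=0$.
\end{lemma}

\begin{proof}
The morphism $1-\alpha$ induces the identity on
$\prod_n\Hom_\sfT(X_n,\Sigma^iY)$ for each integer $i$.
\end{proof}

\begin{lemma}
\label{le:kill}
For each object $X$ and each subobject $K\subseteq HX$ there is a
morphism $\alpha_K\col X\to X_K$ with $\Ker H\alpha_K=K$, such that any
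morphism $\beta\col X\to F$ with $K\subseteq\Ker H\beta$ factors through
$\alpha_K$.
\end{lemma}

\begin{proof}
Let $W$ be the coproduct of one copy of $C$ for each pair $(C,x)$ with
$C\in\Tc$ and $x\in K(C)$, and let $w\col W\to X$ have the components
$x$. Complete $w$ to an exact triangle
$W\xra{w}X\xra{\alpha_K}X_K\to$. Then $\Ker H\alpha_K=\Im Hw=K$. If
$K\subseteq\Ker H\beta$, then $\beta w=0$, so $\beta$ factors through
$\alpha_K$.
\end{proof}

\section{Null morphisms}
\label{se:null}

In this section we compare a colocalizing subcategory $\sfC$ of $\sfT$
with its double orthogonal. A morphism $\phi\col X\to Z$ is called
\emph{$\sfC$-null} if $g\phi=0$ for every morphism $g\col Z\to Y$ with
$Y\in\sfC$. For a set of morphisms this can be tested on a single $g$.

\begin{lemma}
\label{le:test}
Given a set of morphisms $\phi_i\col X_i\to Z$, there is a morphism
$g\col Z\to Y$ with $Y\in\sfC$ such that each $\phi_i$ with $g\phi_i=0$
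is $\sfC$-null.
\end{lemma}

\begin{proof}
For each $\phi_i$ that is not $\sfC$-null, choose $g_i\col Z\to Y_i$
with $Y_i\in\sfC$ and $g_i\phi_i\ne0$. Take
$g=(g_i)\col Z\to\prod Y_i$.
\end{proof}

\begin{proposition}
\label{pr:criterion}
If each $\sfC$-null morphism factors through an object of
${}^\perp\sfC$, then $\sfC=({}^\perp\sfC)^\perp$.
\end{proposition}

\begin{proof}
Set $\sfD=({}^\perp\sfC)^\perp$; this is a colocalizing subcategory
containing $\sfC$. By hypothesis, a $\sfC$-null morphism ending in an
object of $\sfD$ is zero. Applying Lemma~\ref{le:test} to all morphisms
from $\Tc$ to such an object, we see that each object of $\sfD$ admits a
pure monomorphism to an object of $\sfC$.

Fix $Z\in\sfD$. We construct objects $Y_n\in\sfC$, pure monomorphisms
$g_n\col Z\to Y_n$, and morphisms $t_n\col Y_{n+1}\to Y_n$ such that
\[
t_ng_{n+1}=g_n\quad\text{and}\quad\Im Ht_n=\Im Hg_n.
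\]
The morphism $g_0$ exists by the preceding paragraph. Given $g_n$, its
cone $Z_n$ is in $\sfD$, so there is a pure monomorphism $Z_n\to Y_n'$
with $Y_n'\in\sfC$. Complete the composite $Y_n\to Z_n\to Y_n'$ to an
exact triangle
\[
Y_{n+1}\xra{\ t_n\ }Y_n\lto Y_n'\lto.
\]
Then $Y_{n+1}$ is in $\sfC$, and
$\Im Ht_n=\Ker(HY_n\to HZ_n)=\Im Hg_n$. The morphism $g_n$ lifts along
$t_n$ to some $g_{n+1}$, which is a pure monomorphism because $g_n$ is
one.

For a compact object $C$, consider the endomorphism $1-t$ of
$\prod_n\Hom_\sfT(C,Y_n)$. On the subgroup $\prod_n\Hom_\sfT(C,Z)$ it is
surjective, and its kernel there is the diagonal copy of
$\Hom_\sfT(C,Z)$. On the quotient by this subgroup it is the identity.
Hence $1-t$ is surjective with kernel $\Hom_\sfT(C,Z)$. Now form an
exact triangle
\[
Y\lto\prod_nY_n\xra{\ 1-t\ }\prod_nY_n\lto.
\]
The morphism $(g_n)$ lifts to a morphism $Z\to Y$. Since the computation
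above holds for every compact $C$, this lift is inverted by $H$. Thus
$Z\cong Y$ is in $\sfC$.
\end{proof}

\subsection*{Factoring null morphisms}
We say that $\alpha\col X\to X'$ is \emph{weakly $\sfC$-null} if
$h\alpha$ is $\sfC$-null for each morphism $h$ from $X'$ to a
pure-injective object. It suffices to check this for one such $h$ that
is a pure monomorphism, since all others factor through it.

The next lemma is the main step. It takes the place of a large cardinal
axiom, and the reason it works is that $HX$ has only a set of
subobjects.

\begin{lemma}
\label{le:factor}
Each $\sfC$-null morphism $\phi\col X\to Z$ is a composite
$X\xra{\alpha}X'\xra{\psi}Z$ where $\alpha$ is weakly $\sfC$-null and
$\psi$ is $\sfC$-null.
\end{lemma}

\begin{proof}
For each subobject $K\subseteq HX$ choose $\alpha_K\col X\to X_K$ as in
Lemma~\ref{le:kill}, and a pure monomorphism $\iota_K\col X_K\to Q_K$
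with $Q_K$ pure-injective. There are objects $Y,Y'\in\sfC$ and a
morphism $g\col Z\to Y$ with the following properties, for every $K$.
\begin{enumerate}
\item Each morphism $\psi\col X_K\to Z$ with $g\psi=0$ is $\sfC$-null.
\item If $h\iota_K\alpha_K=0$ for all $h\col Q_K\to Y'$, then
$\iota_K\alpha_K$ is $\sfC$-null.
\end{enumerate}
Indeed, (1) is obtained by applying Lemma~\ref{le:test} to the set of
all morphisms from the objects $X_K$ to $Z$. For (2), apply that lemma
to each $\iota_K\alpha_K$ and take the product of the resulting objects.

Set $I=\Hom_\sfT(F,Y')$, where $F$ is defined by the first of the exact
triangles
\[
F\xra{\ u\ }Z\xra{\ g\ }Y\lto\qquad\text{and}\qquad
F'\xra{\ u'\ }F\xra{\ v\ }(Y')^I\lto,
\]
and $v$ is the morphism whose components are the elements of $I$. By the
octahedral axiom, the cone of $uu'$ is an extension of $Y$ by $(Y')^I$,
so it is in $\sfC$. As $\phi$ is $\sfC$-null, it therefore factors
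through $uu'$. Hence $\phi=u\beta$ for a morphism $\beta\col X\to F$
that factors through $u'$, and so
\[
h'\beta=0\quad\text{for all }h'\col F\to Y'.\tag{$\ast$}
\]

Put $K=\Ker H\beta$. By Lemma~\ref{le:kill} one has
$\beta=\gamma\alpha_K$ for some $\gamma\col X_K\to F$. Set
$\psi=u\gamma$. Then $\phi=\psi\alpha_K$ and $g\psi=0$, so $\psi$ is
$\sfC$-null by (1).

The morphism $H(\iota_K\alpha_K)$ vanishes on $K$, and $HQ_K$ is
injective. It thus factors through $H\beta$. By \eqref{eq:pinj} there is
a morphism $e\col F\to Q_K$ with $e\beta=\iota_K\alpha_K$. Now ($\ast$)
and (2) show that $\iota_K\alpha_K$ is $\sfC$-null, so that $\alpha_K$
is weakly $\sfC$-null.
\end{proof}

\begin{proposition}
\label{pr:sequence}
Each $\sfC$-null morphism factors through the homotopy colimit of a
sequence of weakly $\sfC$-null morphisms.
\end{proposition}

\begin{proof}
Let $\phi_0\col X_0\to Z$ be $\sfC$-null. Repeated use of
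Lemma~\ref{le:factor} gives weakly $\sfC$-null morphisms
$\alpha_n\col X_n\to X_{n+1}$ and $\sfC$-null morphisms
$\phi_n\col X_n\to Z$ with $\phi_n=\phi_{n+1}\alpha_n$. The family
$(\phi_n)$ is induced by a morphism $X_\infty\to Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ith:pure}]
Set $\sfC=\Coloc(\sfP)$. Each suspension of an object $P\in\sfP$ is
pure-injective and lies in $\sfC$. Hence $\Hom_\sfT^*(\alpha,P)=0$ for
each weakly $\sfC$-null morphism $\alpha$. By Lemma~\ref{le:hocolim},
the homotopy colimits in Proposition~\ref{pr:sequence} lie in
${}^\perp\sfP={}^\perp\sfC$. Proposition~\ref{pr:criterion} finishes the
proof.
\end{proof}

For the Brown--Comenetz duals of the compact objects,
Theorem~\ref{ith:pure} is the known fact that these cogenerate $\sfT$;
see \cite{Kr02}. Orthogonal classes of pure-injective objects, and the
t-structures they define, have been studied by Laking and Vit\'oria
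\cite{LV}. What matters here is that the double orthogonal is reached
from $\sfP$ by products and triangles alone.

\begin{example}
The Brown--Comenetz dual $IE$ of a spectrum $E$ is pure-injective, and
${}^\perp IE$ consists of the $E$-acyclic spectra. Therefore the
category of $E$-local spectra equals $\Coloc(IE)$.
\end{example}

\section{Homological residue fields}
\label{se:residue}

From now on $(\sfT,\otimes,\one)$ is tensor triangulated in the sense of
\cite[\S8]{BIK}. Thus $\sfT$ is compactly generated and symmetric
monoidal, and $\otimes$ is exact and preserves coproducts in each
variable. The unit is compact, compact objects are dualizable, and the
function object $\fHom(-,-)$ is exact in each variable. In this section
we show how function objects produce pure-injective objects.

We write $\Loc^\otimes(-)$ for the localizing ideal, and
$\Coloc^{\fHom}(-)$ for the Hom closed colocalizing subcategory,
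generated by a class of objects. The isomorphism
\[
\fHom(X\otimes X',Y)\cong\fHom(X,\fHom(X',Y))
\]
is used freely. It shows that, for an object $Y$ and a Hom closed
colocalizing subcategory $\sfC$,
\begin{equation}
\label{eq:ideal}
\{X\in\sfT\mid\fHom(X,Y)\in\sfC\}\quad\text{is a localizing ideal.}
\end{equation}
If $\sfS$ is a localizing ideal, then $\sfS^\perp$ consists of the
objects $Y$ with $\fHom(X,Y)=0$ for all $X\in\sfS$, and it is Hom
closed. Likewise ${}^\perp\sfC$ consists of the objects $X$ with
$\fHom(X,Y)=0$ for all $Y\in\sfC$, and it is a localizing ideal.

\subsection*{The tensor product of functors}
We recall the following from \cite[\S2]{Ba}. The finitely presented
objects of $\sfA$ form an abelian subcategory $\Afp$, which contains
$HC$ for each compact $C$. The category $\sfA$ has a symmetric monoidal
structure that preserves colimits in each variable. The functor $H$ is
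monoidal, and $HX\otimes-$ is exact for each $X\in\sfT$.

In particular, if $\theta$ is phantom then so is $X\otimes\theta$. It
follows by adjunction that $\fHom(X,P)$ is pure-injective whenever $P$
is.

\begin{lemma}
\label{le:pure-coideal}
Let $P$ be pure-injective, and let $Z$ be an object such that
$\fHom(X,P)=0$ implies $\fHom(X,Z)=0$ for all $X$. Then $Z$ is in
$\Coloc^{\fHom}(P)$.
\end{lemma}

\begin{proof}
The class $\sfP=\{\fHom(V,P)\mid V\in\sfT\}$ consists of pure-injective
objects of $\Coloc^{\fHom}(P)$, and ${}^\perp\sfP$ consists of the
objects $X$ with $\fHom(X,P)=0$. So $Z$ is in $({}^\perp\sfP)^\perp$,
which equals $\Coloc(\sfP)$ by Theorem~\ref{ith:pure}.
\end{proof}

\subsection*{Weak rings}
Following \cite{Ba}, a \emph{weak ring} is an object $E$ with a morphism
$\eta\col\one\to E$ such that $E\otimes\eta$ is a split monomorphism. By
symmetry, $\eta\otimes E$ is then also one. Ring objects are weak rings,
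and so is the tensor product of two weak rings.

\begin{lemma}
\label{le:module}
Let $E$ be a weak ring and $Y$ an object. Set $W=\fHom(E,Y)$ and let
$\eps\col E\otimes W\to Y$ be the evaluation.
\begin{enumerate}
\item The object $W$ is a direct summand of $E\otimes W$.
\item If $\xi\col C\to\one$ satisfies $\eps(\eta\xi\otimes W)=0$, then
$\xi\otimes W=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a morphism $\mu\col E\otimes E\to E$, adjunction gives a morphism
$a_\mu\col E\otimes W\to W$ with
$\eps(E\otimes a_\mu)=\eps(\mu\otimes W)$.

(1) Choose $\mu$ with $\mu(E\otimes\eta)=\id$. The adjoint of
$a_\mu(\eta\otimes W)$ is
$\eps(\mu\otimes W)(E\otimes\eta\otimes W)=\eps$, so
$a_\mu(\eta\otimes W)=\id_W$.

(2) This time choose $\mu$ with $\mu(\eta\otimes E)=\id$. Then
\begin{align*}
\eps(\xi\otimes E\otimes W)
&=\eps(\mu\otimes W)(\eta\xi\otimes E\otimes W)\\
&=\eps(E\otimes a_\mu)(\eta\xi\otimes E\otimes W)\\
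&=\eps(\eta\xi\otimes W)(C\otimes a_\mu)=0.
\end{align*}
Up to the symmetry $C\otimes E\cong E\otimes C$, the left hand side is
the adjoint of $\xi\otimes W\col C\otimes W\to W$.
\end{proof}

\subsection*{Homological primes}
A \emph{homological prime} is a maximal proper Serre tensor ideal $\mcB$
of $\Afp$. These form the \emph{homological spectrum} of $\sfT$. Each
$\mcB$ determines a pure-injective weak ring $\eta\col\one\to E_\mcB$;
see \cite[\S3]{BKS} and \cite[Construction~2.11]{Ba}. It has the
following properties.
\begin{enumerate}
\item[(E1)] Each non-zero subobject of $HE_\mcB$ meets $\Im H\eta$
non-trivially.
\item[(E2)] One has $\mcB=\{M\in\Afp\mid M\otimes HE_\mcB=0\}$.
\item[(E3)] For each weak ring $A\ne0$ there is a homological prime
$\mcB$ such that $A\otimes E_\mcB\ne0$ and $\fHom(A,E_\mcB)\ne0$.
\end{enumerate}
Properties (E2) and (E3) are \cite[Proposition~2.14(b)]{Ba} and
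\cite[Theorem~4.7]{Ba}. Property (E1) comes from the construction.
Namely, in the quotient of $\sfA$ by the localizing Serre subcategory
generated by $\mcB$, the morphism $H\eta$ becomes an injective envelope,
and no non-zero subobject of $HE_\mcB$ becomes zero. Since the quotient
functor is exact, (E1) follows.

In the next proof the maximality of $\mcB$ is exploited as in
\cite[Proposition~3.5]{Ba}.

\begin{theorem}
\label{th:residue}
Let $\mcB$ be a homological prime and $Y$ an object such that
$\fHom(E_\mcB,Y)\ne0$. Then the morphism
\[
\delta\col E_\mcB\lto\fHom(\fHom(E_\mcB,Y),Y)
\]
adjoint to the evaluation is a split monomorphism. In particular,
$E_\mcB$ belongs to $\Coloc^{\fHom}(Y)$.
\end{theorem}

\begin{proof}
Set $E=E_\mcB$ and $W=\fHom(E,Y)$. As $HW\otimes-$ is exact, the objects
$M\in\Afp$ with $M\otimes HW=0$ form a Serre tensor ideal. This ideal
contains $\mcB$, by (E2) and Lemma~\ref{le:module}(1). It does not
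contain $H\one$, since $W\ne0$. Hence it equals $\mcB$.

Let $\xi\col C\to\one$ be a morphism with $C$ compact and
$\delta\eta\xi=0$. By adjunction $\eps(\eta\xi\otimes W)=0$, so
$\xi\otimes W=0$ by Lemma~\ref{le:module}(2). The object $M=\Im H\xi$ is
finitely presented and satisfies
\[
M\otimes HW\cong\Im H(\xi\otimes W)=0.
\]
Thus $M$ is in $\mcB$, and (E2) shows that $\xi\otimes E$ is phantom.
Then $\eta\xi=(\xi\otimes E)(C\otimes\eta)$ is a phantom morphism with
compact source, so $\eta\xi=0$.

We have proved that $\Ker H\delta$ meets $\Im H\eta$ trivially. By (E1),
$\delta$ is a pure monomorphism, and it splits because $E$ is
pure-injective.
\end{proof}

\section{Costratification}
\label{se:costratification}

This section contains the proofs of Theorem~\ref{ith:main} and
Corollary~\ref{ico:bijection}. A localizing ideal is \emph{minimal} if
it is non-zero and contains no other non-zero localizing ideal. We begin
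with a statement about a single minimal ideal, which assumes nothing
about the rest of $\sfT$.

\begin{theorem}
\label{th:local}
Let $A$ be a weak ring such that $\Loc^\otimes(A)$ is minimal. If
$\fHom(A,Y)\ne0$, then $\fHom(A,Z)$ belongs to $\Coloc^{\fHom}(Y)$ for
every object $Z$.
\end{theorem}

\begin{proof}
If $X\otimes A\ne0$, then $A$ is in $\Loc^\otimes(X\otimes A)$ by
minimality. So \eqref{eq:ideal}, with $\sfC=0$, yields for all objects
$X$ and $V$ the implication
\[
X\otimes A\ne0\ \text{ and }\ \fHom(A,V)\ne0\quad\Longrightarrow\quad
\fHom(X\otimes A,V)\ne0.\tag{$\ast$}
\]
By (E3) there is an object $E=E_\mcB$ such that $E\otimes A$ and
$P=\fHom(A,E)$ are non-zero. Taking $X=E$ and $V=Y$ in ($\ast$) gives
$\fHom(A,\fHom(E,Y))\ne0$, and hence $\fHom(E,Y)\ne0$. By
Theorem~\ref{th:residue}, the subcategory $\Coloc^{\fHom}(Y)$ contains
$E$. It therefore contains the pure-injective object $P$.

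Suppose that $\fHom(X,P)=0$, that is, $\fHom(X\otimes A,E)=0$. Taking
$V=E$ in ($\ast$) gives $X\otimes A=0$, and so $\fHom(X,\fHom(A,Z))=0$.
Lemma~\ref{le:pure-coideal} now shows that $\fHom(A,Z)$ is in
$\Coloc^{\fHom}(P)\subseteq\Coloc^{\fHom}(Y)$.
\end{proof}

\subsection*{Stratifying families}
A \emph{stratifying family} for $\sfT$ is a set
$(A_p)_{p\in\Omega}$ of weak rings such that the ideals
$\Loc^\otimes(A_p)$ are minimal, pairwise distinct, and together
generate $\sfT$ as a localizing ideal. Given such a family, set
\[
\supp X=\{p\mid A_p\otimes X\ne0\}\quad\text{and}\quad
\cosupp Y=\{p\mid\fHom(A_p,Y)\ne0\}.
\]
These subsets of $\Omega$ do not change when $A_p$ is replaced by any
other generator of $\Loc^\otimes(A_p)$. The (co)support of a subcategory
is the union of the (co)supports of its objects. For
$\mcU\subseteq\Omega$ put
\[
\sfT_\mcU=\{X\mid\supp X\subseteq\mcU\}\quad\text{and}\quad
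\sfT^\mcU=\{Y\mid\cosupp Y\subseteq\mcU\}.
\]
The first is a localizing ideal, and the second is a Hom closed
colocalizing subcategory.

\begin{theorem}
\label{th:classification}
Let $(A_p)_{p\in\Omega}$ be a stratifying family for $\sfT$.
\begin{enumerate}
\item The map $\mcU\mapsto\sfT_\mcU$ is a bijection from the subsets of
$\Omega$ to the localizing ideals of $\sfT$, with inverse $\supp$.
\item The map $\mcU\mapsto\sfT^\mcU$ is a bijection from the subsets of
$\Omega$ to the Hom closed colocalizing subcategories of $\sfT$, with
inverse $\cosupp$.
\item One has $(\sfT_\mcU)^\perp=\sfT^{\Omega\smallsetminus\mcU}$ and
${}^\perp(\sfT^{\Omega\smallsetminus\mcU})=\sfT_\mcU$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $p\ne q$ the object $A_p\otimes A_q$ lies in two distinct minimal
ideals, so it is zero. On the other hand, $A_p$ is a non-zero summand of
$A_p\otimes A_p$. It follows that
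\[
\supp A_p=\{p\}=\cosupp\fHom(A_p,A_p),
\]
and hence that $\supp\sfT_\mcU=\mcU=\cosupp\sfT^\mcU$ for every $\mcU$.

(1) Let $\sfS$ be a localizing ideal and $\mcU=\supp\sfS$. Then
$\sfS\subseteq\sfT_\mcU$. For $p\in\mcU$ the ideal $\sfS$ meets
$\Loc^\otimes(A_p)$ non-trivially, so it contains $A_p$. Given
$X\in\sfT_\mcU$, the localizing ideal $\{V\mid V\otimes X\in\sfS\}$
therefore contains every $A_p$. It thus contains $\one$, and $X$ is in
$\sfS$.

(2) Let $\sfC$ be a Hom closed colocalizing subcategory and
$\mcU=\cosupp\sfC$. Then $\sfC\subseteq\sfT^\mcU$. Fix
$Z\in\sfT^\mcU$. The object $\fHom(A_p,Z)$ is zero for $p\notin\mcU$,
and it lies in $\sfC$ for $p\in\mcU$ by Theorem~\ref{th:local}. So the
localizing ideal $\{V\mid\fHom(V,Z)\in\sfC\}$ from \eqref{eq:ideal}
contains every $A_p$. It thus contains $\one$, and $Z$ is in $\sfC$.

(3) By (1) one has $\sfT_\mcU=\Loc^\otimes(A_p\mid p\in\mcU)$, which
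gives the first equality. The localizing ideal
${}^\perp(\sfT^{\Omega\smallsetminus\mcU})$ contains $A_p$ precisely
when $p$ is not in
$\cosupp\sfT^{\Omega\smallsetminus\mcU}=\Omega\smallsetminus\mcU$. By
(1) it equals $\sfT_\mcU$.
\end{proof}

It remains to find a stratifying family for each notion of
stratification.

\begin{lemma}
\label{le:weak-ring}
Let $C$ be a compact object and $L$ a weak ring with $C\otimes L\ne0$.
Then $\Loc^\otimes(C\otimes L)$ contains a non-zero weak ring.
\end{lemma}

\begin{proof}
Write $C^\vee$ for the dual of $C$. Since
$C^\vee\otimes C\cong\fHom(C,C)$ is a ring object,
$A=C^\vee\otimes C\otimes L$ is a weak ring. It is non-zero, because
$C\otimes L$ is a direct summand of $C\otimes A$.
\end{proof}

\subsection*{Stratification by a ring action}
Let $R$ be a graded-commutative noetherian ring acting canonically on
$\sfT$, that is, through a homomorphism to the graded endomorphism ring
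of $\one$. We use the notation of \cite{BIK}, and the following facts
from Theorem~3.2, Section~5, (8.2), Proposition~8.3, and Theorem~8.6 of
that paper.

One has $\gam_\fp X\cong\gam_\fp\one\otimes X$ and
$\lam^\fp Y\cong\fHom(\gam_\fp\one,Y)$, and the objects $\gam_\fp\one$
generate $\sfT$ as a localizing ideal. An object $Y$ is in
$\lam^\fp\sfT$ if and only if $\lam^{\mathfrak q}Y=0$ for all
$\mathfrak q\ne\fp$. The ideal
$\gam_\fp\sfT=\Loc^\otimes(\gam_\fp\one)$ is generated by objects of the
form $C\otimes L_{\mcZ(\fp)}\one$, where $C$ is a compact Koszul object.
Finally, there is an exact triangle
$\gam_{\mcZ(\fp)}\one\to\one\to L_{\mcZ(\fp)}\one\to$ whose outer terms
have zero tensor product, so that $L_{\mcZ(\fp)}\one$ is a weak ring.

\begin{theorem}
\label{th:ring}
The category $\sfT$ is stratified by $R$ if and only if it is
costratified by $R$.
\end{theorem}

\begin{proof}
Suppose that $\sfT$ is stratified, and set
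$\Omega=\{\fp\in\Spec R\mid\gam_\fp\sfT\ne0\}$. For $\fp\in\Omega$,
Lemma~\ref{le:weak-ring} provides a non-zero weak ring $A_\fp$ in
$\gam_\fp\sfT$. By minimality
$\Loc^\otimes(A_\fp)=\Loc^\otimes(\gam_\fp\one)$. These ideals are
distinct, because their non-zero objects have $R$-support $\{\fp\}$.
Hence $(A_\fp)_{\fp\in\Omega}$ is a stratifying family, and
$\cosupp Y=\{\fp\mid\lam^\fp Y\ne0\}$. The subcategory $\lam^\fp\sfT$ is
zero for $\fp\notin\Omega$. For $\fp\in\Omega$ it equals
$\sfT^{\{\fp\}}$, which is minimal by
Theorem~\ref{th:classification}(2).

The converse is \cite[Theorem~9.7]{BIK}.
\end{proof}

\subsection*{Stratification by the Balmer spectrum}
Suppose that the Balmer spectrum of $\Tc$ is weakly noetherian. Each of
its points $p$ then has an idempotent $g_p=e\otimes f$, constructed by
Balmer and Favi \cite{BF}. Here $f$ is a right idempotent, and hence a
weak ring, while $e$ lies in the localizing subcategory generated by the
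compact objects $C$ with $e\otimes C\cong C$.

The category $\sfT$ is \emph{stratified by its Balmer spectrum} if the
sets $\{p\mid g_p\otimes X\ne0\}$ induce a bijection from localizing
ideals to subsets of the spectrum. In that case the ideals
$\Loc^\otimes(g_p)$ are minimal, distinct, and generate $\sfT$; see
\cite[Theorem~4.1]{BHS}. It is \emph{costratified} if the sets
$\{p\mid\fHom(g_p,Y)\ne0\}$ induce such a bijection for Hom closed
colocalizing subcategories \cite{BCHS}.

\begin{theorem}
\label{th:balmer}
The category $\sfT$ is stratified by its Balmer spectrum if and only if
it is costratified by it.
\end{theorem}

\begin{proof}
Suppose that $\sfT$ is stratified. Since $g_p=e\otimes f$ is non-zero,
there is a compact object $C$ with $e\otimes C\cong C$ and
$C\otimes f\ne0$. Then $C\otimes f\cong C\otimes g_p$, so
$\Loc^\otimes(g_p)$ contains a non-zero weak ring $A_p$ by
Lemma~\ref{le:weak-ring}. By minimality $A_p$ generates this ideal. Thus
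$(A_p)$ is a stratifying family, and Theorem~\ref{th:classification}(2)
applies.

The converse is proved in \cite[\S7]{BCHS}.
\end{proof}

\subsection*{Stratification by the homological spectrum}
No condition on the spectrum is needed here. Following \cite{Ba,BHSZ},
set
\[
\supp^hX=\{\mcB\mid\fHom(X,E_\mcB)\ne0\},\qquad
\cosupp^hY=\{\mcB\mid\fHom(E_\mcB,Y)\ne0\}.
\]
One has $\supp^hE_\mcB=\{\mcB\}$; see \cite[Example~4.8]{Ba}. The
category $\sfT$ is \emph{homologically stratified} if $\supp^h$ is a
bijection from localizing ideals to subsets of the homological spectrum.
Barthel, Heard, Sanders, and Zou \cite[\S\S3--4]{BHSZ} prove that this
implies the first of the conditions below, and is equivalent to the
second.
\begin{enumerate}
\item[(H1)] The ideals $\Loc^\otimes(E_\mcB)$ are minimal and generate
$\sfT$.
\item[(H2)] For all $X$ and $Y$, one has $\fHom(X,Y)=0$ if and only if
$\supp^hX$ and $\cosupp^hY$ are disjoint.
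\end{enumerate}
We call $\sfT$ \emph{homologically costratified} if $\cosupp^h$ is a
bijection from Hom closed colocalizing subcategories to subsets of the
homological spectrum.

\begin{theorem}
\label{th:homological}
The category $\sfT$ is homologically stratified if and only if it is
homologically costratified.
\end{theorem}

\begin{proof}
If $\sfT$ is homologically stratified, then the objects $E_\mcB$ form a
stratifying family, by (H1) and because they have distinct supports. Now
apply Theorem~\ref{th:classification}(2).

For the converse, fix $X$ and set $\sfC=\{Y\mid\fHom(X,Y)=0\}$. By
Theorem~\ref{th:residue}, a prime $\mcB$ is in $\cosupp^h\sfC$ if and
only if $E_\mcB$ is in $\sfC$. So $\cosupp^h\sfC$ is the complement of
$\supp^hX$. The objects $Y$ with $\cosupp^hY\cap\supp^hX=\varnothing$
therefore form a Hom closed colocalizing subcategory that contains
$\sfC$ and has the same cosupport. If $\sfT$ is homologically
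costratified, the two subcategories coincide, and this is (H2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ith:main} and
Corollary~\ref{ico:bijection}]
The theorem is contained in Theorems~\ref{th:ring}, \ref{th:balmer}, and
\ref{th:homological}. Each of their proofs exhibits a stratifying
family, so the corollary follows from
Theorem~\ref{th:classification}.
\end{proof}

\begin{example}
Let $G$ be a finite group and $k$ a field. The category $\StMod(kG)$ is
stratified by $H^*(G,k)$, by \cite{BIK11}. Theorem~\ref{th:ring} and
Corollary~\ref{ico:bijection} thus give
\cite[Theorem~1.1, Corollary~1.2]{BIK} with no further input from
representation theory.
\end{example}

\begin{example}
Let $G$ be a compact Lie group, and $A$ a commutative ring spectrum
whose module category is stratified by its Balmer spectrum $\Omega$. Let
$\sfT$ be the category of modules over the inflation of $A$ to
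$G$-spectra. It is proved in \cite{BHSZ} that homological support
classifies the localizing ideals of $\sfT$ by the sets of pairs
$((G'),p)$, where $(G')$ is a conjugacy class of closed subgroups and
$p\in\Omega$. By Corollary~\ref{ico:bijection}, the same sets classify
the Hom closed colocalizing subcategories of $\sfT$.
\end{example}

\section{Radical localizing ideals}
\label{se:radical}

In this section no support theory is used. Instead we assume that there
is an integer $d\ge1$ such that \emph{each composite of $d$ phantom
morphisms in $\sfT$ is zero}.

If $\Tc$ has at most $\aleph_n$ morphisms, with $n$ finite, then the
pure global dimension of $\sfT$ is at most $n+1$, and one can take
$d=n+2$. See \cite{Ne97} for the countable case and \cite{Be} for the
general one.

For a phantom morphism $\theta\col F\to X$, the morphism
$\theta^{\otimes d}$ is the composite of the $d$ phantom morphisms
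$X^{\otimes j}\otimes\theta\otimes F^{\otimes(d-j-1)}$, where
$0\le j<d$. Hence
\begin{equation}
\label{eq:nilpotent}
\theta^{\otimes d}=0.
\end{equation}

\subsection*{Pure subobjects}
The argument for the next lemma is the one that Mathew \cite[\S3]{Ma}
uses for descent along faithfully flat ring homomorphisms.

\begin{lemma}
\label{le:pure-sub}
If $X\to Z$ is a pure monomorphism, then $X^{\otimes d}$ is in
$\Loc^\otimes(Z)$.
\end{lemma}

\begin{proof}
Form an exact triangle $F\xra{\theta}X\to Z\to$, so that $\theta$ is
phantom. The cone of each of the $d$ factors of $\theta^{\otimes d}$
above is in $\Loc^\otimes(Z)$. By the octahedral axiom, so is the cone
of $\theta^{\otimes d}$. By \eqref{eq:nilpotent}, this cone has
$X^{\otimes d}$ as a direct summand.
\end{proof}

Recall that a localizing subcategory $\sfS$ generated by a set is the
kernel of a localization functor; see
\cite[Proposition~4.9.1, Theorem~7.2.1]{Kr10}. Thus each object $Z$ fits
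in an exact triangle $Z'\to Z\to Z''\to$ with $Z'\in\sfS$ and
$Z''\in\sfS^\perp$, and $\sfS={}^\perp(\sfS^\perp)$.

\begin{proposition}
\label{pr:set}
There is a set $\sfG$ of objects of $\sfT$ such that
$\sfS=\Loc(\sfS\cap\sfG)$ for every radical localizing ideal $\sfS$.
\end{proposition}

\begin{proof}
Set $\sfG_0=\Tc$. Given the set $\sfG_n$, choose $\alpha_K\col X\to X_K$
as in Lemma~\ref{le:kill} for each $X\in\sfG_n$ and each
$K\subseteq HX$, and let $\sfG_{n+1}$ be the set of these objects $X_K$.
Let $\sfG$ consist of one homotopy colimit for each sequence
$X_0\to X_1\to\cdots$ of chosen morphisms with $X_n\in\sfG_n$.

We claim that any morphism $\phi_0\col X_0\to Z$ with $X_0\in\Tc$ and
$Z\in\sfS$ factors through an object of $\sfS\cap\sfG$. Given
$\phi_n\col X_n\to Z$, put $K=\Ker H\phi_n$ and $X_{n+1}=(X_n)_K$, and
write $\phi_n=\phi_{n+1}\alpha_K$. The resulting morphism
$X_\infty\to Z$ is a pure monomorphism, because $\Ker H\phi_n$ maps to
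zero in $HX_{n+1}$. Lemma~\ref{le:pure-sub} gives
$X_\infty^{\otimes d}\in\sfS$. As $\sfS$ is a radical ideal, $X_\infty$
is in $\sfS$. This proves the claim.

Set $\sfS'=\Loc(\sfS\cap\sfG)$. For $Z\in\sfS$ take an exact triangle
$Z'\to Z\to Z''\to$ with $Z'\in\sfS'$ and $Z''\in(\sfS')^\perp$. Then
$Z''$ is in $\sfS$, so the claim shows that $HZ''=0$. Hence $Z\cong Z'$
is in $\sfS'$.
\end{proof}

\subsection*{Tensor powers of weakly null morphisms}
The next lemma allows us to use Proposition~\ref{pr:sequence} without
knowing any pure-injective object in $\sfC$.

\begin{lemma}
\label{le:power}
Let $\sfC$ be a Hom closed colocalizing subcategory. If
$\alpha\col X\to X'$ is weakly $\sfC$-null, then $\alpha^{\otimes d}$ is
$\sfC$-null.
\end{lemma}

\begin{proof}
Choose an exact triangle $F\xra{\theta}X'\xra{\iota}Q\to$ with $\theta$
phantom and $Q$ pure-injective. For any morphisms $\psi\col V\to V'$ and
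$h\col X'\otimes V'\to Y$ with $Y\in\sfC$, we claim that
\[
h(\theta\otimes\psi)=0\quad\Longrightarrow\quad
h(\alpha\otimes\psi)=0.\tag{$\ast$}
\]
Indeed, let $h'\col X'\to\fHom(V,Y)$ be adjoint to $h(X'\otimes\psi)$.
The hypothesis says that $h'\theta=0$, so $h'$ factors through $\iota$.
Since $\iota\alpha$ is $\sfC$-null and $\fHom(V,Y)$ is in $\sfC$, one
gets $h'\alpha=0$. This is the conclusion of ($\ast$).

Now let $h\col(X')^{\otimes d}\to Y$ be a morphism with $Y\in\sfC$. We
show by induction that
$h(\alpha^{\otimes j}\otimes\theta^{\otimes(d-j)})=0$ for $0\le j\le d$.
For $j=0$ this follows from \eqref{eq:nilpotent}. To pass from $j$ to
$j+1$, use the symmetry to move the $(j+1)$st factor to the front, and
apply ($\ast$) with
$\psi=\alpha^{\otimes j}\otimes\theta^{\otimes(d-j-1)}$. The case $j=d$
is the assertion.
\end{proof}

\begin{theorem}
\label{th:radical}
If $\sfC$ is a Hom closed colocalizing subcategory and ${}^\perp\sfC$ is
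radical, then $\sfC=({}^\perp\sfC)^\perp$.
\end{theorem}

\begin{proof}
Let $X_\infty$ be the homotopy colimit of a sequence of weakly
$\sfC$-null morphisms $\alpha_n\col X_n\to X_{n+1}$. By
Propositions~\ref{pr:criterion} and \ref{pr:sequence}, it suffices to
show that $X_\infty$ is in ${}^\perp\sfC$.

Let $V$ be the homotopy colimit of the morphisms $\alpha_n^{\otimes d}$.
It lies in ${}^\perp\sfC$, by Lemmas~\ref{le:power} and
\ref{le:hocolim}. The morphisms $X_n^{\otimes d}\to X_\infty^{\otimes d}$
are induced by a morphism $V\to X_\infty^{\otimes d}$, which $H$ sends
to the canonical map
\[
\varinjlim\,(HX_n)^{\otimes d}\lto(\varinjlim HX_n)^{\otimes d}.
\]
This is invertible, because the tensor product of $\sfA$ preserves
colimits in each variable and the diagonal of $\mathbb N^d$ is cofinal.
Hence $X_\infty^{\otimes d}\cong V$ is in the radical ideal
${}^\perp\sfC$, and therefore so is $X_\infty$.
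\end{proof}

\begin{proof}[Proof of Theorem~\ref{ith:radical}]
By Proposition~\ref{pr:set}, a radical localizing ideal $\sfS$ is
generated by a subset of $\sfG$. So there is only a set of them, each is
the kernel of a localization functor, and $\sfS={}^\perp(\sfS^\perp)$.
Together with Theorem~\ref{th:radical} this gives the bijection.
\end{proof}

\subsection*{Applications}
Under the standing assumption on phantoms, the bijection between
localizing and colocalizing subcategories in
Theorem~\ref{th:classification} does not require weak rings.

\begin{corollary}
\label{co:radical}
Suppose that $X\in\Loc^\otimes(X\otimes X)$ for every object $X$. Then
$\sfS\mapsto\sfS^\perp$ is a bijection from all localizing ideals to all
Hom closed colocalizing subcategories of $\sfT$. This applies whenever
$\sfT$ is generated by its minimal localizing ideals.
\end{corollary}

\begin{proof}
The hypothesis says that each localizing ideal is radical, so the first
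assertion follows from Theorem~\ref{ith:radical}.

Suppose that $\sfT$ is generated by minimal ideals $\Loc^\otimes(V_i)$.
If $X\otimes V_i\ne0$, then $V_i$ is in $\Loc^\otimes(X)$, and hence
$X\otimes V_i$ is in $\Loc^\otimes(X\otimes X)$. It remains to note that
$X$ lies in the localizing ideal generated by the objects
$X\otimes V_i$.
\end{proof}

\begin{example}
Let $Y$ be a spectrum such that $Y^*(X\wedge X)=0$ implies $Y^*(X)=0$.
Every colocalizing subcategory of spectra is Hom closed
\cite[Lemma~8.7]{BIK}, and one can take $d=2$. By
Theorem~\ref{ith:radical}, localization with respect to the cohomology
theory $Y^*$ exists, and the local spectra are exactly those in
$\Coloc(Y)$.
\end{example}

\begin{example}
Let $A$ be a countable commutative von Neumann regular ring. Then
$\sfS\mapsto\sfS^\perp$ is a bijection between the localizing and the
colocalizing subcategories of the derived category $\sfD(A)$. This
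includes the countable atomless Boolean ring, whose derived category is
not generated by the residue fields and is not stratified; see
\cite{St}.

Indeed, the unit generates $\sfD(A)$, so localizing subcategories are
ideals and colocalizing ones are Hom closed. One can take $d=2$. All
$A$-modules are flat, and monomorphisms of modules are pure in
$\sfD(A)$. As $A$ is hereditary, each complex is the direct sum of its
shifted cohomology modules. By Corollary~\ref{co:radical}, it therefore
suffices to show that each module $M$ lies in $\sfS=\Loc(M\otimes M)$.

A cyclic module $N$ satisfies $N\otimes N\cong N$. By
Lemma~\ref{le:pure-sub}, each cyclic submodule of a module in $\sfS$ is
thus in $\sfS$. A cyclic submodule $N$ of $M$ embeds in $M\otimes M$ as
$N\otimes N$, so the direct sum $P_0$ of all of them is in $\sfS$. Hence
so is the direct sum $P_1$ of the cyclic submodules of the kernel of
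$P_0\to M$. Finally, $M$ is a direct summand of the cone of
$P_1\to P_0$.
\end{example}

\end{document}
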